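\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathcal I}
\newcommand{\EE}{\mathcal E}
\newcommand{\Sol}{\mathcal S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dsp}{(-\Delta_p)^s}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{The sharp range of H\"older gradient estimates for fractional $p$-caloric functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $s\in(0,1)$ and $p\in(1,\infty)$, we prove that bounded fractional $p$-caloric functions satisfy an interior $C^{1,\alpha}$ estimate if and only if $p<2/(1-s)$. This includes the whole singular range $1<p<2$, and the tail need not be continuous in time. For $p\geq 2/(1-s)$ the optimal spatial regularity is $C^{0,sp/(p-2)}$. Stationary solutions satisfy an interior $C^{1,\alpha}$ estimate for all $s$ and $p$.
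\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq1$, $s\in(0,1)$ and $p\in(1,\infty)$. We study the equation
\begin{equation}\label{eq:main}
\p_tu+\dsp u=0,\qquad
\dsp u(x):=\mathrm{P.V.}\int_{\R^d}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{d+sp}}\dd y .
\end{equation}
For the local $p$-Laplacian, H\"older estimates for the gradient of parabolic solutions go back to \cite{DF}. We determine exactly when such estimates hold for \eqref{eq:main}.

In the stationary case, Lipschitz estimates were obtained in \cite{BT,BS}. Giovagnoli, Jesus and Silvestre \cite{GJS1} proved $C^{1,\alpha}$ regularity for $2\leq p<2/(1-s)$, and source terms were added in \cite{GJ}. Zhang \cite{Z} treated globally bounded solutions with $1<p<2$ and $sp>p-1$. For $p\geq2/(1-s)$, the estimates that we know of stop at the H\"older exponent $sp/(p-2)\le1$, see \cite{BDLMS,BS}.

For the evolution, H\"older estimates are in \cite{BLS,Liao,GLT} and Lipschitz estimates in \cite{JSU,P}. The closest work to ours is \cite{GJS2}, where Giovagnoli, Jesus and Silvestre prove the H\"older gradient estimate for $2<p<2/(1-s)$, assuming that $u$ is continuous in time with values in the tail space. Our main result removes that assumption and the restriction $p>2$.

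We write $Q_{\tau,r}:=(-\tau,0]\times B_r$ and $\Tail(v)^{p-1}:=\int_{B_2^c}|v(y)|^{p-1}|y|^{-d-sp}\dd y$. Given $M>0$, we consider solutions in $Q_{2\Theta,2}$ such that
\begin{equation}\label{eq:data}
\|u\|_{L^\infty(Q_{2\Theta,2})}+\esssup_{-2\Theta<t\leq0}\Tail(u(t,\cdot))\leq M,\qquad \Theta:=M^{2-p}.
\end{equation}

\begin{theorem}\label{t:main}
Let $1<p<2/(1-s)$ and let $u$ be a weak solution of \eqref{eq:main} in $Q_{2\Theta,2}$ satisfying \eqref{eq:data}. Then $u$ is differentiable in $x$ in $Q_{\Theta,1}$, and for $(t,x),(\tau,y)\in Q_{\Theta,1}$,
\[
|\nabla u(t,x)|\leq CM,\qquad
|\nabla u(t,x)-\nabla u(\tau,y)|\leq CM\bigl(\Theta^{-\alpha}|t-\tau|^\alpha+|x-y|^\alpha\bigr),
\]
where $\alpha>0$ and $C$ depend only on $d,s,p$.

If $0\leq\beta\leq1$ and $1<p<(1+\beta)/(1-s)$, the same holds for continuous weak solutions of $\p_tu+\dsp u=f$ with $\esssup_t\|f(t,\cdot)\|_{C^{0,\beta}(B_2)}\leq M^{p-1}$. The constants then also depend on $\beta$.
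\end{theorem}

The next result shows that this range is sharp, and gives the optimal regularity outside it.

\begin{theorem}\label{t:sharp}
Let $p\geq2/(1-s)$ and $\vartheta_*:=sp/(p-2)\in(0,1]$.
\begin{enumerate}
\item[(a)] A weak solution of \eqref{eq:main} in $Q_{2\Theta,2}$ with \eqref{eq:data} satisfies $[u(t,\cdot)]_{C^{0,\vartheta_*}(B_1)}\leq C(d,s,p)M$ for $t\in(-\Theta,0]$.
\item[(b)] For some $t_0>0$, there is a bounded Lipschitz solution in $(0,t_0]\times\R^d$ which is not $C^1$ in $x$ at any time.
\item[(c)] If $\vartheta_*<\vartheta\leq1$, every bounded $u_0\in C^{0,\vartheta}(\R^d)$ equals $u(0,\cdot)$ for a bounded solution $u$ in some strip $(-t_0,t_0]\times\R^d$.
\end{enumerate}
\end{theorem}

This obstruction does not affect stationary solutions.

\begin{theorem}\label{t:elliptic}
Let $s\in(0,1)$ and $p\in(1,\infty)$ be arbitrary. There are $\alpha>0$ and $C$, depending only on $d,s,p$, such that every weak solution of $\dsp u=0$ in $B_2$ satisfies
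\[
\|u\|_{C^{1,\alpha}(B_1)}\leq C\bigl(\|u\|_{L^\infty(B_2)}+\Tail(u)\bigr).
\]
If $p\geq2/(1-s)$, any $\alpha<\min\{1,p-2\}$ is allowed, with $C$ depending also on $\alpha$.
\end{theorem}

The exponent in Theorem~\ref{t:main} is not explicit, and we do not claim uniformity as $s\to1$. The only regularity result that we import is the following.

\begin{theorem}[{\cite[Theorem 1.1]{Liao}}]\label{t:liao}
For all $p>1$ and $s\in(0,1)$, locally bounded weak solutions of \eqref{eq:main} in $(t_1,t_2]\times\Omega$ are locally H\"older continuous there.
\end{theorem}

\subsection{Strategy of the proof}

The proof in \cite{GJS2} runs a De Giorgi iteration on the linearized equation. For $p<2$ the linearized kernel has no pointwise upper bound, so we avoid that equation. We use the Ishii--Lions method \cite{IL} throughout. Its nonlocal form is due to \cite{BCI}, and it was applied to $\dsp$ in \cite{BT}.

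The main tool is Proposition~\ref{p:contact}. At a contact point $(x,y)$ we compare the jump $z$ from $x$ with a slightly deformed jump $T(z)$ from $y$, chosen so that the two increments of $u$ are ordered. The localization error then falls on the kernel rather than on the nonlinearity. It is linear in the size of the perturbation for every $p>1$. This is in the spirit of Caffarelli's sup-convolutions with variable radius \cite{C}. The gain from concavity is also linear, and comes from a reflection as in \cite{LR}.

The \textbf{first stage} is a Lipschitz estimate. After it we may assume that $\nabla u$ takes values in a ball. In the \textbf{second stage} we shrink this ball, unless at some time $u$ is close to an affine function whose slope lies on its boundary. A related rigidity statement for entire stationary solutions is \cite[Lemma 2.3]{Z}. In the \textbf{third stage} we show that in this flat case $\nabla u$ is close to that slope, so the ball shrinks again. Such alternatives are classical \cite{DF}, and the use of the Ishii--Lions method in the flat case comes from \cite{GJS1,GJS2}.

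\subsection{Notation}

We set
\[
J(r):=|r|^{p-2}r,\qquad k(z):=|z|^{-d-sp},\qquad \sigma:=2-p(1-s)<2 .
\]
Thus $|z|^{p-1}k(z)=|z|^{1-\sigma-d}$, and $p<2/(1-s)$ means $\sigma>0$. We fix a radial nonincreasing $\chi\in C_c^\infty(B_1)$ with $\chi=1$ in $B_{1/2}$, and let $k_R(z):=\chi(z/R)k(z)$. Note that $|D^jk_R(z)|\leq C_j|z|^{-j}k(z)$ uniformly in $R$. The operator $A_R$ is $\dsp$ with $k$ replaced by $k_R$. Constants are \emph{universal} if they depend only on $d,s,p,\beta$.

\section{Preliminaries}

\subsection{Weak solutions}

A weak solution of $\p_tu+\dsp u=f$ in $I\times\Omega$ is a function
\[
u\in C(I;L^2_{\rm loc}(\Omega))\cap L^p_{\rm loc}(I;W^{s,p}_{\rm loc}(\Omega)),\qquad
\int_{\R^d}\frac{|u(\cdot,y)|^{p-1}}{(1+|y|)^{d+sp}}\dd y\in L^\infty_{\rm loc}(I),
\]
which satisfies the equation in the sense of distributions. Here $\dsp u$ acts on test functions by
\[
\EE(u,\varphi):=\frac12\iint J(u(x)-u(y))(\varphi(x)-\varphi(y))\,k(x-y)\dd x\dd y .
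\]
Solutions of $\p_tu+A_Ru=g$ are defined in the same way, without the condition at infinity. They will always be continuous in $I\times(\Omega+B_R)$, with $g$ bounded.

We often use that $J(b)-J(a)$ is comparable to $(|a|+|b|)^{p-2}(b-a)$ when $a<b$. We also need the following standard fact, compare \cite[Section 3]{KKL}.

\begin{lemma}\label{l:sphere}
If $\Lambda^{-1}\leq|q|\leq\Lambda$ and $0\leq\eta\leq\Lambda$, then
\[
\int_{S^{d-1}}\bigl[J(q\cdot\nu+\eta)-J(q\cdot\nu-\eta)\bigr]\dd\nu\leq C(\Lambda)\,\eta .
\]
\end{lemma}

\begin{proof}
We may assume $\eta\leq|q|/2$. The distribution of $q\cdot\nu$ has a bounded density on $[-\frac34|q|,\frac34|q|]$, and $J'$ is locally integrable. Hence $\int J'(q\cdot\nu+\tau)\dd\nu\leq C$ for $|\tau|\leq\eta$. Integrate in $\tau$.
\end{proof}

\subsection{Scaling and tails}\label{ss:scaling}

Let $u$ be a solution satisfying \eqref{eq:data}, and let $(t_0,x_0)\in Q_{\Theta,1}$. We replace $u$ by $M^{-1}u(t_0+\Theta r^{sp}t,x_0+rx)$, with $r$ small and universal. The new function, which we call \emph{normalized}, is a solution in $Q_{3,12}$ with
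\[
|u|\leq1\ \text{ in }Q_{3,12},\qquad \int_{\R^d}\frac{|u(t,y)|^{p-1}}{(1+|y|)^{d+sp}}\dd y\leq C,\qquad \|f(t,\cdot)\|_{C^{0,\beta}(B_{12})}\leq1 .
\]
It is continuous in $Q_{3,12}$, by assumption or by Theorem~\ref{t:liao}.

The hypothesis on $\beta$ in Theorem~\ref{t:main} reads $\beta>1-\sigma$. Since $p-1=1-\sigma+sp$, we may assume $\beta\leq\min\{1,p-1\}$. When $f=0$ we take $\beta=\min\{1,p-1\}$. For a fixed $R\in(0,1]$ let
\begin{equation}\label{eq:H}
H_R(t,x,\lambda):=\int_{\R^d}J(\lambda-u(t,y))\,(k-k_R)(x-y)\dd y .
\end{equation}
For $x\in B_{10}$ and $|\lambda|\leq1$, this function is bounded, Lipschitz in $x$, and nondecreasing and $C^{0,\beta}$ in $\lambda$. Therefore, with $g:=f-H_R(t,x,u)$, we have in $Q_{3,10}$
\begin{equation}\label{eq:local}
\p_tu+A_Ru=g,\qquad g(t,x)-g(t,y)\leq C_R|x-y|^\beta+C_R\bigl(u(t,y)-u(t,x)\bigr)_+^\beta .
\end{equation}

\section{The equation at a contact point}

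Given $t,x,y$, we write
\begin{equation}\label{eq:UV}
a:=x-y,\quad \rho:=|a|,\quad U(z):=u(t,x+z)-u(t,x),\quad V(z):=u(t,y+z)-u(t,y).
\end{equation}
The difference $A_Ru(t,x)-A_Ru(t,y)$ is represented by
\[
\II=\II(U,V):=\liminf_{\eps\to0}\int_{|z|>\eps}\bigl[J(V)-J(U)\bigr]k_R\dd z .
\]

\subsection{From the weak formulation to a pointwise inequality}

The next lemma holds for all $s$ and $p$. It uses a single time variable, which is why no continuity of the tail is needed.

\begin{lemma}\label{l:twopoint}
Let $\p_tu+A_Ru=g$ in a cylinder containing $(t_0,x_0)$ and $(t_0,y_0)$. Suppose that $W:=u(t,x)-u(t,y)-\phi(t,x,y)$ has a local maximum at $X_0=(t_0,x_0,y_0)$ relative to $\{t\leq t_0\}$. Assume that near $X_0$ the function $\phi$ is $C^2$, $\nabla_x\phi\neq0$, $\nabla_y\phi\neq0$, and $g(t,x)-g(t,y)\leq G(x,y)$ a.e., with $G$ continuous. Then
\[
\p_t\phi+\II\leq G\qquad\text{at }X_0 .
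\]
\end{lemma}

\begin{proof}
Adding a quadratic polynomial to $\phi$, we may assume that $W(X_0)=0$ is a strict maximum in $\mathcal N=[t_0-r,t_0]\times\overline B_r(x_0)\times\overline B_r(y_0)$. Let $\zeta:=(W+\theta)_+$ in $\mathcal N$, extended by zero. Its support shrinks to $X_0$ as $\theta\downarrow0$. Fix a small $\eps<r/4$ and split $A_R=A'+A''$ according to $|z|\leq\eps$ and $|z|>\eps$. The function $A''u$ is continuous. Let $\EE'$ be the form of $A'$.

Test the equation in the variable $x$ with $\zeta(\cdot,\cdot,y)$ and integrate in $y$. Do the same with $x$ and $y$ exchanged, and subtract. The time derivatives contribute
\[
\frac12\iint\zeta(t_0,x,y)^2\dd x\dd y+\iiint\zeta\,\p_t\phi .
\]
To justify this, use the equation for the backward Steklov averages of $u$ and form $\zeta$ from these averages. These test functions converge uniformly and weakly in the energy spaces, while the averages of $A'u$ converge strongly in the dual spaces.

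For fixed $(t,y)$, $\zeta$ is a nondecreasing function of $u(t,x)-\phi$. Since $J$ is increasing, $\EE'(u,\zeta)\geq\EE'(\phi,\zeta)$ in the variable $x$. In the same way $-\EE'(u,\zeta)=\EE'(-u,\zeta)\geq\EE'(\phi,\zeta)$ in the variable $y$. By Taylor's formula, the oddness of $J$ and Lemma~\ref{l:sphere}, we have $|A'\phi|\leq C\eps^{2-\sigma}$ near $X_0$ in either variable. Hence
\[
\iiint\zeta\,\bigl[\p_t\phi+A''u(t,x)-A''u(t,y)-G-C\eps^{2-\sigma}\bigr]\leq0 .
\]
Divide by $\iiint\zeta$, and let $\theta\to0$ and then $\eps\to0$.
\end{proof}

\subsection{\texorpdfstring{Estimating $\II$}{Estimating I}}

From here through Section~\ref{s:proof} we assume $\sigma>0$, and we set
\[
\gamma:=\tfrac1{16}\min\{1,\sigma+\beta-1\},\qquad\text{so that}\qquad 16\gamma\leq\min\{\sigma,sp\},\quad \beta\geq1-\sigma+16\gamma .
\]

\begin{proposition}\label{p:contact}
For every $\Lambda\geq1$ there are $c_0,C_0>0$, depending only on $\Lambda,d,s,p,\beta$, with the following property. Let $R\geq1$ and $\rho,\delta\in(0,1]$ with $\kappa:=\delta\rho^{1/4}\leq c_0$. Let $e\in S^{d-1}$ and $b\in\R^d$ with $|b|\leq\Lambda\kappa$. Suppose that $\Phi:B_2\to\R$ and $U,V\in C(B_{3R})$ vanish at the origin and satisfy:
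\begin{enumerate}
\item[(H1)] $|\nabla\Phi|+\rho|D^2\Phi|\leq\Lambda$ in $B_{\rho/2}$, $e\cdot\nabla\Phi(0)\geq\Lambda^{-1}$, and $\lambda\mapsto\Phi(-\lambda e)$ is nonincreasing for $|\lambda|\leq\delta\rho$;
\item[(H2)] $U(z)-V(z')\leq\Phi(z-z')+b\cdot z+\Lambda\delta|z|^2$ for $z,z'\in B_1$;
\item[(H3)] either $U(z)\leq V(z+\delta\rho e)$ in $B_{2R}$, or $\delta=1$ and $U(z)\leq V(z+\rho e)+\Lambda\rho$ in $B_{2R}$;
\item[(H4)] $U(z)\leq\Lambda|z|$ and $V(z)\geq-\Lambda|z|$ in $B_{3R}$.
\end{enumerate}
Then there is a function $\lambda$ with $|\lambda|\leq\delta\rho$ such that $\widetilde V(z):=V(z+\lambda(z)e)$ satisfies
\begin{equation}\label{eq:contactA}
\II\geq\frac12\int_{B_{R/4}}\bigl[J(\widetilde V)-J(U)\bigr]_+k\dd z-C_0\,\delta\rho^{1-\sigma+2\gamma}.
\end{equation}
If moreover $\Phi(\tau n)+\Phi(-\tau n)\leq-\mu\tau^2/\rho$ for $|\tau|<\rho/2$, with some $n\in S^{d-1}$ and $\mu\in(0,1]$, then
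\begin{equation}\label{eq:contactB}
\II\geq\bigl(c_0\mu-C_0\,\delta\rho^{2\gamma}\bigr)\rho^{1-\sigma}.
\end{equation}
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\Lambda$.

\emph{Step 1: the deformation.} Let $q_0:=\nabla\Phi(0)$, $\ell:=\rho^{3/4}/(5\Lambda^5)$, and
\[
\lambda_0(z):=\frac{b\cdot z+5\Lambda^5\delta\rho^{-1/2}|z|^2}{e\cdot q_0},\qquad
\lambda(z):=\chi(z/\ell)\lambda_0(z)+\bigl(1-\chi(z/\ell)\bigr)\delta\rho .
\]
In $B_\ell$ we have $|\lambda_0|\leq2\Lambda^2\kappa|z|\leq\frac25\delta\rho$, so $\lambda_0\leq\lambda\leq\delta\rho$. By (H1),
\[
\Phi(-\lambda e)\leq\Phi(-\lambda_0e)\leq-\lambda_0\,e\cdot q_0+\Lambda\lambda_0^2/\rho\leq-b\cdot z-\Lambda\delta|z|^2 .
\]
Thus (H2) gives $U\leq\widetilde V$ in $B_\ell$. In the first case of (H3), it follows that $U\leq\widetilde V$ in $B_{2R}$.

In the second case we replace $U$ by $\min\{U,\widetilde V\}$, which preserves (H2) and (H4). This changes $U$ by at most $\Lambda\rho$, and only at points with $|z|\geq\ell$ and $|U|+|\widetilde V|\leq C|z|$. So $\II$ changes by at most $C\rho^{p-1}\ell^{-sp}$ if $p<2$, and by at most $C\rho\ell^{-\sigma}$ if $p\geq2$. Both are bounded by $C\rho^{1-\sigma+2\gamma}$. We may therefore assume $U\leq\widetilde V$ in $B_{2R}$.

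We have $|\nabla\lambda|\leq C\kappa\mathbf 1_{B_\ell}$, $|\lambda|\leq C\kappa\min\{|z|,\ell\}$ and $|D^2\lambda|\leq C\kappa/\rho$. For $c_0$ small, $T(z):=z+\lambda(z)e$ is a diffeomorphism of $\R^d$. The kernel $\tilde k:=(k_R\circ T)\det DT$ is supported in $B_{2R}$ and satisfies
\begin{equation}\label{eq:ktilde}
|\tilde k-k_R|\leq C\kappa\min\{1,\ell/|z|\}\,k,\qquad
|\tilde k(z)-\tilde k(-z)|\leq C\kappa\frac{|z|}{\rho}\,k(z)\quad\text{for }|z|\leq\rho .
\end{equation}
In particular $\tilde k\geq k/2$ in $B_{R/4}$.

\emph{Step 2: an intermediate function.} Let $q:=q_0+b$, so that $1/(2\Lambda)\leq|q|\leq2\Lambda$. Note that $q_0\cdot T(z)=q\cdot z+O(|z|^2/\rho)$. For $|z|\leq\rho/4$ we use (H2) with the pairs $(z,0)$ and $(0,T(z))$. For larger $z$ we use (H4). This gives
\[
U\leq q\cdot z+E,\qquad \widetilde V\geq q\cdot z-E,\qquad E(z):=C|z|\min\{1,|z|/\rho\}.
\]
Let $Z(z)$ be the point of $[U(z),\widetilde V(z)]$ closest to $q\cdot z$. Then $|Z-q\cdot z|\leq E$. Changing variables in the term with $V$,
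\[
\int_{|z|>\eps}[J(V)-J(U)]k_R=\int_{|T(z)|>\eps}[J(\widetilde V)-J(Z)]\tilde k+\int_{|z|>\eps}[J(Z)-J(U)]k_R+\mathcal R_\eps,
\]
where
\[
\mathcal R_\eps:=\int_{|T(z)|>\eps}J(Z)\tilde k-\int_{|z|>\eps}J(Z)k_R .
\]
The first two integrands on the right are nonnegative. So \eqref{eq:contactA} follows once we bound $\mathcal R_\eps$.

\emph{Step 3: the remainder.} Write $J(Z)=J(q\cdot z)\mathbf 1_{B_\rho}+Y$. By Lemma~\ref{l:sphere}, $\int_{\p B_r}|Y|k$ is at most $Cr^{1-\sigma}/\rho$ for $r<\rho$. It is at most $Cr^{-\sigma}$ for $r>\rho$. We use \eqref{eq:ktilde} and $\min\{1,\ell/r\}\leq(\rho^{3/4}/r)^{1-8\gamma}$. As $\eps\to0$, the contribution of $Y$ to $\mathcal R_\eps$ is bounded by
\[
C\kappa\rho^{1-\sigma}+C\kappa\int_\rho^\infty r^{-\sigma}\bigl(\rho^{3/4}/r\bigr)^{1-8\gamma}\dd r\leq C\delta\rho^{1-\sigma+2\gamma}.
\]
The odd function $J(q\cdot z)\mathbf 1_{B_\rho}$ contributes nothing to the second integral in $\mathcal R_\eps$. In the first integral, we replace $\{|T(z)|>\eps\}$ by the symmetric set $\{|DT(0)z|>\eps\}$. These sets differ in measure $O(\eps^{d+1})$, so the error is $O(\eps^{2-\sigma})$. On the symmetric set, the second bound in \eqref{eq:ktilde} gives at most $C\kappa\rho^{1-\sigma}$. This proves \eqref{eq:contactA}.

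\emph{Step 4: reflection.} Let $D:=\widetilde V-U\geq0$ and $z^*:=z-2(n\cdot z)n$. For $|z|<\rho/8$, add the inequalities (H2) for the pairs $(z,T(z^*))$ and $(z^*,T(z))$. We get
\[
D(z)+D(z^*)\geq-\Phi(z-z^*)-\Phi(z^*-z)-C\kappa\rho\geq4\mu(n\cdot z)^2/\rho-C\kappa\rho .
\]
Let $\Sigma$ be the set of $z$ with $c_1\rho<|z|<2c_1\rho$ for which $|n\cdot z|$, $|q\cdot z|/|q|$ and $|q\cdot z^*|/|q|$ all exceed $c_2|z|$. It is invariant under $z\mapsto z^*$. Choose $c_2$ so that $\Sigma$ fills at least half of the annulus. Then choose $c_1<1/16$ so that $E\leq|q\cdot z|/2$ in $\Sigma$.

In $\Sigma$, $|Z|$ is comparable to $\rho$, and so $|U|+|\widetilde V|$ is comparable to $\rho+D$. Hence $J(\widetilde V)-J(U)\geq c\rho^{p-2}\min\{D,\rho\}$ there. Pairing $z$ with $z^*$, we obtain
\[
\int_\Sigma\bigl[J(\widetilde V)-J(U)\bigr]k\dd z\geq(c\mu-C\kappa)\rho^{1-\sigma}.
\]
Since $\kappa\leq\delta\rho^{2\gamma}$, \eqref{eq:contactB} follows from \eqref{eq:contactA}.
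\end{proof}

\section{First stage: the Lipschitz estimate}

We use the modulus $\omega_1(r):=r-\frac14r^{1+\gamma}$. It is concave and satisfies $\frac12\leq\omega_1'\leq1$ on $[0,8]$.

\begin{lemma}\label{l:lip}
If $u$ is normalized, then $u(t,\cdot)$ is Lipschitz in $B_1$ with a universal constant, for all $t\in[-1/2,0]$.
\end{lemma}

\subsection{Setting up the Ishii--Lions method}\label{ss:IL}

This setup is valid for all $s,p$ and is used again in Section~\ref{s:sharp}. Let $u$ be continuous with $|u|\leq\Lambda_0$ in $Q_{3,12}$. Fix $x_*\in B_5$, $t_*\in\{-2,-1\}$ and $m>0$. Let $\omega$ be $\omega_1$ or a power $r^\vartheta$ with $0<\vartheta<1$. We want to show that, for $K$ large,
\begin{equation}\label{eq:ILgoal}
u(t,x)-u(t,y)\leq\phi:=K(t-t_*)^{-m}\omega(|x-y|)+8\Lambda_0|x-x_*|^2
\end{equation}
for $t\in(t_*,0]$ and $x,y\in\overline B_4(x_*)$. Taking $x=x_*$ then gives the modulus of continuity $C\omega$ for $t\geq t_*+1/2$.

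If \eqref{eq:ILgoal} fails, the difference of its two sides attains a positive maximum. Indeed, $u$ is uniformly continuous and $(t-t_*)^{-m}\to\infty$ as $t\downarrow t_*$. At a maximum point we use the notation \eqref{eq:UV} and set $P:=K(t-t_*)^{-m}\omega(\rho)$. Then $\rho>0$ and
\begin{equation}\label{eq:ILpos}
P+8\Lambda_0|x-x_*|^2<u(t,x)-u(t,y)\leq2\Lambda_0 .
\end{equation}
Thus $|x-x_*|<1/2$, and both $\rho$ and $\rho/P$ tend to zero uniformly as $K\to\infty$. For $K$ large, $\nabla_x\phi$ and $\nabla_y\phi$ do not vanish. For $|z|,|z'|\leq3$ we have $U(z)\leq V(z+a)$, and by maximality
\begin{equation}\label{eq:ILmax}
U(z)-V(z')\leq\frac{P}{\omega(\rho)}\bigl[\omega(|a+z-z'|)-\omega(\rho)\bigr]+8\Lambda_0\bigl(2(x-x_*)\cdot z+|z|^2\bigr).
\end{equation}

\subsection{Proof of Lemma~\ref{l:lip}}

We use \eqref{eq:local} with $R=1$, and apply the setup twice with $\Lambda_0=1$ and $m=1/\gamma$. The first time, $\omega(r)=r^{1/2}$ and $t_*=-2$. The second time, $\omega=\omega_1$, $t_*=-1$ and $x_*\in B_1$.

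In both cases we apply Proposition~\ref{p:contact} to $(\rho/P)U$ and $(\rho/P)V$, with
\[
\delta=1,\quad e=n=\frac a\rho,\quad \Phi(z)=\frac{\rho}{\omega(\rho)}\bigl[\omega(|a+z|)-\omega(\rho)\bigr],\quad b=\frac{16\rho}{P}(x-x_*),\quad \mu=c\rho^\gamma .
\]
Conditions (H1)--(H3) are immediate. Condition (H4) follows from \eqref{eq:ILmax} and the concavity of $\omega$. It remains to check $|b|\leq C\rho^{1/4}$. In the first case this holds because $P\geq\rho^{1/2}$. In the second case, \eqref{eq:ILpos} and the H\"older estimate from the first case give $|x-x_*|^2\leq C\rho^{1/2}$.

For $K$ large, \eqref{eq:contactB} and the homogeneity of $J$ yield $\II\geq c\rho^\gamma P^{p-1}\rho^{-sp}$. Since $P\leq2$, we have $(t-t_*)^{-1}\leq C\rho^{-\gamma}$, so $\p_t\phi\geq-CP\rho^{-\gamma}$. As $u(t,x)>u(t,y)$, Lemma~\ref{l:twopoint} and \eqref{eq:local} give
\[
c\rho^\gamma P^{p-1}\rho^{-sp}\leq CP\rho^{-\gamma}+C\rho^\beta .
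\]
From $\rho\leq P\leq2$ we get $P^{p-2}\rho^{-sp}\geq c\rho^{-\min\{\sigma,sp\}}$ and $P^{p-1}\rho^{-sp}\geq\rho^{1-\sigma}$. The left-hand side is therefore at least $c\rho^{-15\gamma}(P+\rho^\beta)$. This is a contradiction for $K$ large. \qed

\section{Controlling long jumps and the oscillation in time}

We now describe the class of solutions that the iteration preserves.

\begin{definition}
A pair $(\xi,L)$ is \emph{admissible} if either
\[
\text{(D)}\quad \xi=0,\ L=1,\qquad\text{or}\qquad \text{(N)}\quad |\xi|=1,\ 0<L\leq1/4 .
\]
Let $(\xi,L)$ be admissible, $R\geq40$ and $\eps\in(0,1]$. The class $\Sol(\xi,L;R,\eps)$ consists of the continuous functions $u$ on $Q_{1,4R}$ such that $u(t,x)-\xi\cdot x$ is $L$-Lipschitz in $x$ and
\[
\p_tu+A_Ru=g,\qquad |g(t,x)-g(t,y)|\leq\eps L|x-y|^\beta\qquad\text{in }Q_{1,4}.
\]
We say that $u$ is \emph{$\eta$-flat} at time $t$ in the direction $\nu\in S^{d-1}$ if
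\[
\osc_{x\in B_3}\bigl(u(t,x)-(\xi+L\nu)\cdot x\bigr)\leq\eta L .
\]
\end{definition}

The constants in this section and the next two do not depend on $\xi$, $L$ or $R$.

\begin{lemma}\label{l:far}
Let $(\xi,L)$ be admissible, $R\geq40$, and let $v(x)-\xi\cdot x$ be $L$-Lipschitz in $B_{4R}$. For $x,y\in B_4$ and $1\leq r\leq R$,
\[
\int_{r<|z|<R}\bigl|J(v(x+z)-v(x))-J(v(y+z)-v(y))\bigr|k\dd z\leq CLr^{-\gamma}|x-y|^\beta .
\]
\end{lemma}

\begin{proof}
Let $\rho=|x-y|$. The two arguments of $J$ are bounded by $2|z|$ and differ by at most $2L\rho$. For $p\geq2$ this gives the bound $CL\rho r^{-\sigma}$. For $p<2$ in case (D) it gives $C\rho^{p-1}r^{-sp}$.

For $p<2$ in case (N), the integrand is at most $k\int_{-2L\rho}^{2L\rho}J'(v(x+z)-v(x)+\tau)\dd\tau$. We have $\frac34\leq\p_\xi v\leq\frac54$. Integrating along lines parallel to $\xi$ gives $\int_{B_{r'}}J'(v(x+z)-\lambda)\dd z\leq C(r')^{d+p-2}$ for all $\lambda\in\R$ and $r'\leq R$. Summing over dyadic annuli, we again get $CL\rho r^{-\sigma}$.
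\end{proof}

The next proof follows \cite[Lemma 5.1]{GJS2}, keeping track of the factor $L$.

\begin{lemma}\label{l:time}
If $u\in\Sol(\xi,L;R,1)$ and $x,y\in B_3$, then $t\mapsto u(t,x)-u(t,y)$ has $C^{0,1/2}$ seminorm at most $CL$ on $(-1,0]$.
\end{lemma}

\begin{proof}
Let $\zeta_r$ be a standard mollifier of radius $r\leq1$, and set $F(t):=\int[u(t,x+w)-u(t,y+w)]\zeta_r(w)\dd w$. Then $|F(t)-u(t,x)+u(t,y)|\leq2Lr$.

We compute $F'$ from the weak formulation. The source contributes at most $CL$, and so do the jumps $|z|>1$ by Lemma~\ref{l:far}. Every increment of $u$ in the direction $z$ is within $L|z|$ of $\xi\cdot z$. Hence the jumps $|z|\leq1$ contribute at most
\[
\int_{B_1}\bigl[J(\xi\cdot z+L|z|)-J(\xi\cdot z-L|z|)\bigr]\,\|\zeta_r(\cdot+z)-\zeta_r\|_{L^1}\,k\dd z\leq\frac{CL}{r},
\]
where we used Lemma~\ref{l:sphere} in case (N). So $|F'|\leq CL/r$. Given two times $t,t'$, take $r=|t-t'|^{1/2}$.
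\end{proof}

\section{Second stage: the non-flat case}

\begin{lemma}\label{l:nonflat}
There is a universal $\tau_1\in(0,1/4)$ such that, for all $\tau\in(0,\tau_1]$ and $\eta>0$, some $\eps\in(0,1/4)$ has the following property. If $u\in\Sol(\xi,L;R,\eps)$ is not $\eta$-flat at any time in $[-4\tau,-2\tau]$ in any direction, then $u-\xi\cdot x$ is $(1-\eps)L$-Lipschitz in $x$ in $Q_{\tau,1}$.
\end{lemma}

\begin{proof}
Let $v:=(u-\xi\cdot x)/L$, which is $1$-Lipschitz in $x$. Choose a smooth $h:[-4\tau,0]\to[-1,2]$ with $h(-4\tau)=-1$ and $h(t)=1-t/(4\tau)$ for $t\geq-2\tau$. Fix $x_*\in B_1$ and set
\[
w(t,r):=-h(t)r-r^{1+\gamma}+3r^2,\qquad
W:=v(t,x)-v(t,y)-|x-y|-\eps\bigl[w(t,|x-y|)+4|x-x_*|^2\bigr].
\]
It suffices to prove $W\leq0$ in $[-4\tau,0]\times\overline B_4\times\overline B_4$. The lemma then follows by taking $x=x_*$ and $y\to x_*$.

Suppose that $W$ has a positive maximum. At that point $w(t,\rho)+4|x-x_*|^2<0$. This forces $t>-4\tau$, $0<\rho<1$ and $4|x-x_*|^2<3\rho$. In particular $x\in B_2$ and $y\in B_3$. Moreover
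\begin{equation}\label{eq:almost}
v(t,x)-v(t,y)>(1-3\eps)\rho .
\end{equation}
We apply Proposition~\ref{p:contact} with
\[
\Phi(z)=\xi\cdot z+L\bigl[|a+z|-\rho\bigr]+\eps L\bigl[w(t,|a+z|)-w(t,\rho)\bigr],\qquad \delta=4\eps L,\qquad b=8\eps L(x-x_*).
\]
We take $e=a/\rho$ in case (D) and $e=\xi$ in case (N). For $\eps$ small, (H1), (H2) and (H4) hold with a universal $\Lambda$, and $\kappa\leq c_0$. In both cases, \eqref{eq:almost} gives
\[
u(t,x+z)-u(t,y+z+\delta\rho e)\leq\xi\cdot(a-\delta\rho e)+L|a-\delta\rho e|\leq\xi\cdot a+L\rho-\tfrac34\delta\rho\leq u(t,x)-u(t,y).
\]
This is (H3). Lemma~\ref{l:twopoint} yields
\begin{equation}\label{eq:nonflat}
-\eps Lh'(t)\rho+\II\leq\eps L\rho^\beta .
\end{equation}

When $\rho$ is below a universal constant, \eqref{eq:contactB} applies with $n=a/\rho$ and $\mu=c\eps L\rho^\gamma$. Otherwise we use \eqref{eq:contactA}. In either case $\II\geq\eps L\rho^{1-\sigma+\gamma}(c-C\rho^\gamma)$, and therefore
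\[
-h'(t)\leq\rho^{\gamma-\sigma}(C\rho^\gamma-c)
\]
with universal constants. The right-hand side has a universal upper bound on $(0,1)$ and tends to $-\infty$ as $\rho\to0$. If $\tau_1$ is small, it follows that $t<-2\tau$ and $\rho\geq\rho_0(\tau)>0$. Now \eqref{eq:nonflat} and \eqref{eq:contactA} give
\begin{equation}\label{eq:smallgain}
\int_{B_{10}}\bigl[J(\widetilde V)-J(U)\bigr]_+k\dd z\leq C(\tau)\,\eps L .
\end{equation}

We claim that there are $\eta'\in(0,1)$, depending only on $\eta,\rho_0,d$, and $X\in B_3$ such that
\[
v(t,X+a)-v(t,X)\leq\rho-\eta' .
\]
If not, the Arzel\`a--Ascoli theorem gives a $1$-Lipschitz function $\bar v$ on $B_4$ and a vector $\bar a$ with $\rho_0\leq|\bar a|\leq1$ such that $\bar v(X+\bar a)-\bar v(X)=|\bar a|$ for all $X\in B_3$. By non-flatness, $\osc_{B_3}(\bar v-\nu\cdot x)\geq\eta$ for every unit vector $\nu$. But $\bar v$ has slope one along each segment $[X,X+\bar a]$, so $\nabla\bar v=\bar a/|\bar a|$ a.e.\ in $B_3$. This contradiction proves the claim.

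Let $B':=B_{\eta'/8}(X-y)\subset B_{10}$. By the claim, \eqref{eq:almost} and $|\widetilde V-V|\leq2\delta\rho$, for $\eps$ small we have
\[
\widetilde V-U\geq L\bigl(\tfrac34\eta'-11\eps\bigr)\geq L\eta'/2\qquad\text{in }B' .
\]
Also $c\eta'\leq|U|+|\widetilde V|\leq C$ on at least half of $B'$. In case (D) this follows from the last display, and in case (N) from $\p_\xi U\geq3/4$. So the left-hand side of \eqref{eq:smallgain} is at least $c(\eta')L$. This is impossible for $\eps$ small.
\end{proof}

\section{Third stage: the flat case}

\begin{lemma}\label{l:flat}
There is a universal $\tau_2\in(0,1/4)$ such that the following holds for $\tau\in(0,\tau_2]$. If $u\in\Sol(\xi,L;R,1)$ is $\tau^{1/\gamma}$-flat at a time $t_*\in[-4\tau,-2\tau]$ in the direction $\nu$, then $u-(\xi+L\nu)\cdot x$ is $L/8$-Lipschitz in $x$ in $Q_{\tau,1}$.
\end{lemma}

\begin{proof}
Let $\xi':=\xi+L\nu$ and $v:=(u-\xi'\cdot x)/L$, which is $2$-Lipschitz in $x$. By Lemma~\ref{l:time}, $\osc_{B_3}v(t,\cdot)\leq C\sqrt\tau$ for $t\in[t_*,0]$. Fix $x_*\in B_1$ and set
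\[
\psi(t):=(t_*+\tau-t)_+^{1/\gamma},\qquad W:=v(t,x)-v(t,y)-\tfrac18\omega_1(|x-y|)-|x-x_*|^2-\psi(t).
\]
Since $\psi=0$ for $t\geq-\tau$, it suffices to prove $W\leq0$ in $[t_*,0]\times\overline B_3\times\overline B_3$.

Suppose that $W$ has a positive maximum. At that point $\rho>0$, and $t>t_*$ by flatness. We also have $\rho+|x-x_*|^2\leq C\sqrt\tau$, so $x,y\in B_2$. The Lipschitz bound gives $|x-x_*|^2+\psi(t)\leq2\rho$, whence $|\psi'(t)|\leq C\rho^{1-\gamma}$.

We apply Proposition~\ref{p:contact} with
\[
\Phi(z)=\xi'\cdot z+\tfrac L8\bigl[\omega_1(|a+z|)-\omega_1(\rho)\bigr],\qquad b=2L(x-x_*),\qquad n=a/\rho,\qquad\mu=cL\rho^\gamma .
\]
We take $(e,\delta)=(\nu,1)$ in case (D) and $(e,\delta)=(\xi,3L)$ in case (N). In both cases $\p_e\Phi\geq1/2$, and (H1), (H2), (H4) hold. Since $U-V\leq2L\rho$, the second form of (H3) holds in case (D). The first form holds in case (N) because $\p_\xi V\geq3/4$.

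By Lemma~\ref{l:twopoint} and \eqref{eq:contactB}, after dividing by $L$,
\[
c\rho^{1-\sigma+\gamma}\leq C\rho^{1-\sigma+2\gamma}+C\rho^{1-\gamma}+\rho^\beta\leq C\rho^{1-\sigma+2\gamma}.
\]
As $\rho\leq C\sqrt{\tau}$, this is a contradiction for $\tau_2$ small.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $\tau=\min\{\tau_1,\tau_2\}$ and $\eta=\tau^{1/\gamma}$, and let $\eps$ be given by Lemma~\ref{l:nonflat}. These constants do not depend on $R$.

Let $u\in\Sol(\xi,L;R,\eps)$. We claim that there are $m\in[1/2,2]$ and an admissible pair $(\xi_+,L_+)$ such that
\[
u-m\xi_+\cdot x\ \text{ is $mL_+$-Lipschitz in $x$ in }Q_{\tau,1},\qquad L_+\geq L/10,\qquad mL_+\leq(1-\eps)L .
\]
If Lemma~\ref{l:flat} applies, take $m=|\xi+L\nu|\in[3/4,5/4]$, $\xi_+=(\xi+L\nu)/m$ and $L_+=L/(8m)$. Otherwise Lemma~\ref{l:nonflat} applies. We then take $(m,\xi_+,L_+)=(1-\eps,0,1)$ in case (D), and $(1,\xi,(1-\eps)L)$ in case (N).

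For $\theta\leq1/(4R)$ with $2^{|p-2|}\theta^\sigma\leq\tau$, set
\[
u_+(t,x):=(m\theta)^{-1}u(m^{2-p}\theta^\sigma t,\theta x).
\]
Then $u_+-\xi_+\cdot x$ is $L_+$-Lipschitz in $x$ in $Q_{1,4R}$. In $Q_{1,4}$,
\[
\p_tu_++A_Ru_+=m^{1-p}\theta^{\sigma-1}g(m^{2-p}\theta^\sigma t,\theta x)-(A_{R/\theta}-A_R)u_+ .
\]
The kernel $k_{R/\theta}-k_R$ lies between $0$ and $k$, and vanishes unless $R/2<|z|<R/\theta$. We apply Lemma~\ref{l:far} to $mu_+$, with radius $R/\theta$ and $r=R/2$. The $C^{0,\beta}$ seminorm in $x$ of the right-hand side is at most
\[
CL\bigl(\theta^{\sigma+\beta-1}+R^{-\gamma}\bigr).
\]
Fix $R$ large and then $\theta$ small so that this is at most $\eps L/10$. Then $u_+\in\Sol(\xi_+,L_+;R,\eps)$, and the step can be repeated.

Now let $u$ be normalized and let $K$ be the constant of Lemma~\ref{l:lip}. By \eqref{eq:local}, $\p_tu+A_{1/4}u$ is $C^{0,\beta}$ in $x$ in $Q_{1/2,1}$ with a universal bound. The computation above shows that, for a small universal $\theta_0$,
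\[
u_0(t,x):=(K\theta_0)^{-1}u(K^{2-p}\theta_0^\sigma t,\theta_0x)\in\Sol(0,1;R,\eps).
\]
We iterate starting from $u_0$ and scale back. With $\theta_1:=2^{-|p-2|}\theta^\sigma$, we find vectors $q_j$ such that
\[
u_0-q_j\cdot x\ \text{ is $(1-\eps)^j$-Lipschitz in $x$ in }Q_{\theta_1^j,\theta^j},\qquad j\geq0 .
\]
By Section~\ref{ss:scaling}, this holds around every point of $Q_{\Theta,1}$. Hence $\nabla u$ exists at each such point. The stated bounds follow with any $\alpha>0$ such that $1-\eps\leq\min\{\theta,\theta_1\}^\alpha$.
\end{proof}

\section{\texorpdfstring{The range $p\geq2/(1-s)$}{The remaining range}}\label{s:sharp}

From now on $\sigma\leq0$, $f=0$ and $\beta=1$. Thus $p>2$, $sp\leq p-2$, and $|z|^{p-1}k(z)$ is locally integrable.

\subsection{The H\"older estimate}

By \eqref{eq:local}, the next lemma applies to normalized solutions. It proves Theorem~\ref{t:sharp}(a) when $\vartheta_*<1$.

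\begin{lemma}\label{l:holder}
Let $0<\vartheta<1$ with $\vartheta\leq\vartheta_*$. Suppose that $u$ is continuous with $|u|\leq\Lambda_0$ in $Q_{3,12}$, and $\p_tu+A_1u=g$ in $Q_{3,10}$. Assume that
\[
g(t,x)-g(t,y)\leq\Lambda_0|x-y|\qquad\text{whenever }u(t,x)-u(t,y)>\Lambda_0|x-y| .
\]
Then $[u(t,\cdot)]_{C^{0,\vartheta}(B_5)}\leq C(\vartheta,\Lambda_0)$ for $t\in[-1,0]$.
\end{lemma}

\begin{proof}
We use Section~\ref{ss:IL} with $\omega(r)=r^\vartheta$, $t_*=-2$ and $m=1/(p-2)$. For $K$ large, \eqref{eq:ILmax} gives
\[
U\leq E,\qquad V\geq-E,\qquad U-V\leq C|z|,\qquad E(z):=CP\min\{|z|/\rho,(|z|/\rho)^\vartheta\}.
\]
Let $\Gamma:=P^{p-1}\rho^{-sp}$. For $N\geq8$, to be fixed before $K$, split $k_1=k_{N\rho}+k'$.

Let $Z(z)$ be the point of $[U(z),V(z+a)]$ closest to zero. Then $|Z|\leq CE$ for $|z|\geq\rho$. Since $\vartheta(p-1)-sp\leq\vartheta$, translating the term with $V$ gives
\[
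\int[J(V)-J(U)]k'\geq\int J(Z)\bigl[k'(z+a)-k'(z)\bigr]\geq-C\rho\int_{|z|>N\rho/4}E^{p-1}\frac{k}{|z|}\geq-CN^{\vartheta-1}\Gamma .
\]
Where $U>V$, both functions are bounded by $E$ in absolute value. There $J(U)-J(V)\leq C(P/\rho)^{p-2}|z|^{p-1}$. The integral of this against $k_{N\rho}$ is at most $C(N)(\rho/P)\Gamma$. Finally, at $z=-a/2$, \eqref{eq:ILmax} gives
\[
V-U\geq P\bigl[2-(1/2)^\vartheta-(3/2)^\vartheta\bigr]-C\rho .
\]
The bracket is positive, and the same bounds give $V-U\geq cP$ in $B_{c\rho}(-a/2)$. This ball contributes at least $c\Gamma$.

Choosing $N$ and then $K$ large, we get $\II\geq c\Gamma$. By Lemma~\ref{l:twopoint}, $c\Gamma\leq\Lambda_0\rho+mP/(t+2)\leq CP/(t+2)$. On the other hand $\vartheta\leq\vartheta_*$ implies $\Gamma\geq K^{p-2}P/(t+2)$. This is a contradiction for $K$ large.
\end{proof}

\subsection{The critical case}

Suppose that $u$ is $C^{0,\vartheta}$ in $x$ with $\vartheta>sp/(p-1)$. Then $A_Ru$ is an absolutely convergent integral. Let $\eta$ be a smooth cutoff function, let $h\in\R^d$ be small, and set $T(x):=x+\eta(x)h$ and $v:=u\circ T$. A change of variables gives
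\begin{equation}\label{eq:deform}
E(x):=A_Rv(x)-(A_Ru)(Tx)=\int J(v(x)-v(y))\,\mathfrak m(x,y)\dd y,
\end{equation}
where $\mathfrak m(x,y):=k_R(x-y)-k_R(Tx-Ty)\det DT(y)$. This kernel vanishes for $|x-y|\geq2R$, and
\begin{equation}\label{eq:m}
|\mathfrak m|+|x-y|\,|\nabla_x\mathfrak m|\leq C|h|\,k(x-y).
\end{equation}
In particular $|E|\leq C|h|$.

\begin{proof}[Proof of Theorem~\ref{t:sharp}(a) when $sp=p-2$]
Let $u$ be normalized. Apply Lemma~\ref{l:holder} with some $\vartheta>sp/(p-1)$. Then $A_1u$ is continuous in $[-1,0]\times B_3$, and \eqref{eq:local} holds at every point of $B_3$ after integration in time.

Take $\eta\in C_c^\infty(B_2)$ with $0\leq\eta\leq1$ and $\eta=1$ in $B_1$. It suffices to show that, for a universal $K$ and all small $\eps$,
\[
u(t,x+\eta(x)h)-u(t,x)<m(t):=K\eps(t+1)^{-1/(p-2)}\qquad\text{for }|h|\leq\eps,\ x\in B_3,\ t\in(-1,0].
\]
Suppose that equality occurs for the first time at $(t,x,h)$, and write $m=m(t)$. Set
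\[
Y(y):=u(t,y)-u(t,x),\qquad D(y):=m+Y(y)-Y(Ty)\geq0,\qquad G:=J(Y)-J(Y-D)\geq0 .
\]
Then $A_1v-A_1u=\int G(y)k_1(x-y)\dd y$ at $(t,x)$. Since $v>u$ there, \eqref{eq:local} and \eqref{eq:deform} give
\[
m'(t)+\int G(y)k_1(x-y)\dd y\leq C\eps .
\]
We claim that the integral is at least $c(m/\eps)^{p-2}m=cK^{p-2}m/(t+1)$. This is a contradiction for $K$ large.

To prove the claim, let $\rho:=\eps\eta(x)>0$ and $S:=m/\rho\geq K/\eta(x)$. In a ball $B^*:=B_{c\eta(x)}(x)$ we have $\eta(x)/2\leq\eta\leq2\eta(x)$. So $|Ty-y|\leq2\rho$ in $B^*$. Chaining steps of length $\rho/2$, we also get
\[
|Y(y)-Y(y')|\leq2S|y-y'|+m\qquad\text{in }B^* .
\]
Let $r\leq1$ be the largest radius with $\max_{\overline B_r(x)}Y\geq Sr/8$. Since $Y(Tx)=m$ and $Y\leq2$, we have $8\rho\leq r\leq16/S$. For $K$ large, $B_{8r}(x)\subset B^*\cap B_{1/2}(x)$. There is a ball $B'\subset B_{2r}(x)$ of radius $r/64$ in which $Y\geq3Sr/32-m$.

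Let $n:=\lceil r/\rho\rceil$. For $y\in B'$ and $0\leq j\leq n$, the points $y_j:=T^jy$ satisfy $|y_j-x|\leq4n\rho<8r$. By the maximality of $r$, $Y(y_n)\leq nm/2$. Therefore
\[
\sum_{j<n}D(y_j)=nm+Y(y_0)-Y(y_n)\geq nm/2-m\geq Sr/4 .
\]
We deduce that
\begin{equation}\label{eq:orbit}
\sum_{j<n}G(y_j)\geq c(Sr)^{p-1}.
\end{equation}
If $r\leq32\rho$, this follows from $n\leq32$ and $G\geq cD^{p-1}$. If $r>32\rho$, then $Y(y_0)\geq Sr/16$. We have $G(y_j)=\int_{I_j}J'$ with $I_j:=[Y(y_j)-D(y_j),Y(y_j)]$, and $Y(y_{j+1})\geq\min I_j$. So either all the $I_j$ lie above $Sr/32$, or they cover $(Sr/32,Sr/16)$. Both cases give \eqref{eq:orbit}.

Since $n\eps\leq2r/\eta(x)\leq32/K$, the Jacobians of the maps $T^j$ are bounded below. Integrating \eqref{eq:orbit} over $B'$ gives $n\int_{B_{8r}(x)}G\geq cr^d(Sr)^{p-1}$. As $sp=p-2$,
\[
\int G(y)k_1(x-y)\dd y\geq c\,\frac\rho r\,r^{-sp}(Sr)^{p-1}=cS^{p-2}m\geq c(m/\eps)^{p-2}m .\qedhere
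\]
\end{proof}

\subsection{Counterexamples}

The solutions below satisfy the equation pointwise, with absolutely convergent integrals. They are weak solutions by Fubini's theorem.

\begin{proof}[Proof of Theorem~\ref{t:sharp}(c)]
Since $\vartheta(p-2)>sp$, for $v,w$ in a bounded subset of $C^{0,\vartheta}(\R^d)$ we have
\[
\|\dsp v-\dsp w\|_\infty\leq C\|v-w\|_\infty\int\min\{|z|^\vartheta,1\}^{p-2}k\dd z\leq C\|v-w\|_\infty .
\]
Taking for $w$ zero or a translate of $v$, we see that $\dsp$ maps bounded subsets of $C^{0,\vartheta}$ to bounded subsets. Consider the functions $u\in C([-t_0,t_0];L^\infty)$ with $\|u(t)\|_{C^{0,\vartheta}}\leq\|u_0\|_{C^{0,\vartheta}}+1$, with the uniform metric. For $t_0$ small, $u\mapsto u_0-\int_0^t\dsp u$ is a contraction of this complete space. Its fixed point is the desired solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}(b)]
On functions of $x_1$ alone, the operator is a constant multiple of the one-dimensional one. So we take $d=1$. Note that $k(y)\leq C|y|^{1-p}$ for $|y|\leq3$. Let
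\[
u_0(x):=\chi(x)\,x^2\cos(1/x),
\]
which is even and Lipschitz.

\emph{Step 1: existence.} With the kernel $k\mathbf 1_{\{|z|>\eps\}}$, the equation is a locally Lipschitz ODE in $C_0(\R)$. Its flow is nonexpansive in the uniform norm, as one sees at an extremum of the difference of two solutions. The solution with datum $u_0$ is therefore global and even, and it keeps the uniform and Lipschitz bounds of $u_0$. Its time derivative is bounded by $C\int\min\{|z|,1\}^{p-1}k<\infty$. Letting $\eps\to0$ along a subsequence, we obtain an even Lipschitz solution $u$ of \eqref{eq:main}. It is $C^1$ in time and $|u|\leq1$.

\emph{Step 2: quadratic growth.} Let $w(t,x):=u(t,x)-u(t,0)$. We claim that, for $K$ large and all $\eps>0$,
\[
|w(t,x)|<(2+Kt)(x^2+\eps^2)\qquad\text{for }0\leq t\leq1/K .
\]
This holds for $t=0$ and for $|x|\geq1$. Suppose that equality first occurs at $(t,x)$, say with $w>0$. Let $r^2:=x^2+\eps^2\leq1$. Omitting $t$,
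\[
Kr^2\leq\p_tw=\int\bigl[J(w(y)-w(x))k(y-x)-J(w(y))k(y)\bigr]\dd y .
\]
For $|y|\leq2r$ we have $w(y)-w(x)\leq9r|y-x|$ and $|w(y)|\leq C\min\{|y|,r^2\}$. This region contributes at most $Cr^p+Cr^2$.

For $|y|>2r$, both $|w(x)|$ and $|w(y)|$ are at most $C\mu(y)$, where $\mu(y):=\min\{y^2,1\}$. Replacing $J(w(y)-w(x))$ by $J(w(y))$ costs at most $Cr^2\int\mu^{p-2}k$. Since $w$ is even, what remains equals
\[
\frac12\int_{|y|>2r}J(w(y))\bigl[k(y-x)+k(y+x)-2k(y)\bigr]\dd y\leq Cr^2\int\mu^{p-1}y^{-2}k\dd y .
\]
Both integrals involving $\mu$ converge, because their integrands are $O(|y|^{p-3})$ near zero. Thus $K\leq C$, which proves the claim. Letting $\eps\to0$, we get $|w(t,x)|\leq3x^2$ for $t\leq1/K$.

\emph{Step 3: the oscillations persist.} Let $x_j:=1/(j\pi)$. Then $\rho:=x_j-x_{j+1}$ is comparable to $x_j^2$. By Step 2, the increments \eqref{eq:UV} at $x_j$ and $x_{j+1}$ satisfy
\[
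|U|+|V|\leq C\min\{|z|,\rho+z^2,1\},\qquad |U-V|\leq C\rho .
\]
Hence
\[
|\p_tu(t,x_j)-\p_tu(t,x_{j+1})|\leq C\int_{|z|<\rho}|z|^{p-1}k+C\rho\int_{|z|>\rho}\min\{\rho+z^2,1\}^{p-2}k\leq C\rho .
\]
Initially $(-1)^j(u_0(x_j)-u_0(x_{j+1}))=x_j^2+x_{j+1}^2\geq c\rho$. So there is $t_0>0$ such that
\[
(-1)^j\,\frac{u(t,x_j)-u(t,x_{j+1})}{x_j-x_{j+1}}\geq\frac c2\qquad\text{for all }j\geq1,\ t\leq t_0 .
\]
Therefore $u(t,\cdot)$ is not $C^1$ near the origin.
\end{proof}

\section{Stationary solutions}

For $\sigma>0$, Theorem~\ref{t:elliptic} is a special case of Theorem~\ref{t:main}. We keep the assumption $\sigma\leq0$ and use that the long jumps act as a strictly monotone term of order zero. By Theorem~\ref{t:sharp}(a), stationary solutions are locally H\"older with exponent $\vartheta_*>sp/(p-1)$, so the equation holds pointwise. Set $\theta:=\min\{1,p-2\}$ and $m:=\lceil2p\rceil$.

\begin{proposition}\label{p:elliptic}
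Let $\dsp u=0$ in $B_{12}$, with $u(0)=0$, $\sup_{B_1}|u|=1$, $|u|\leq144$ in $B_{12}$, and
\[
\int_{\R^d}|u(y)|^{p-1}(1+|y|)^{-d-sp-m}\dd y\leq\Lambda .
\]
Then $\|u\|_{C^{1,\alpha}(B_1)}\leq C(\alpha,\Lambda)$ for every $\alpha\in(0,\theta)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the term of order zero.} Let $H=H_R(x,\lambda)$ be as in \eqref{eq:H}, so that $A_Ru+H(x,u)=0$. Put
\[
b:=1+\int|u(y)|^{p-2}(1+|y|)^{-d-sp}\dd y .
\]
This number is finite, but we have no upper bound for it. We claim that in $B_{10}\times[-144,144]$
\begin{equation}\label{eq:Hbounds}
\|H\|_{C^{1,\theta}}\leq Cb,\qquad \p_\lambda H\geq(cb-C)_+,
\end{equation}
with constants depending on $R$. The second bound follows by differentiating \eqref{eq:H}. So does the first bound for $H-F$, where $F:=H(\cdot,0)$. By hypothesis, $|D^mF|\leq C$.

For any ball $B_\eps(x_0)\subset B_{10}$, the function $u-300\eps^{-2}|x-x_0|^2$ attains its maximum over $B_{12}$ inside that ball. At that point $A_Ru\geq-C_\eps$, and so $F\leq C_\eps b$. Arguing in the same way from below, we get $\|F\|_\infty\leq C_\eps b+2\eps\|\nabla F\|_\infty$. Combine this with the interpolation inequality $\|F\|_{C^2}\leq C(\|F\|_\infty+\|D^mF\|_\infty)$ and take $\eps$ small. This proves \eqref{eq:Hbounds}.

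By \eqref{eq:Hbounds} with $R=1$, Lemma~\ref{l:holder} applies to $g=-H_1(x,u)$ with $\Lambda_0$ independent of $b$. Hence $[u]_{C^{0,\vartheta}(B_5)}\leq C$ for a fixed $\vartheta>sp/(p-1)$. There are then two balls in $B_2$, of a controlled radius $r_0\leq1/4$, on which $|u|\leq1/4$ and $|u|\geq3/4$ respectively. For each $\lambda$ we have $|\lambda-u|\geq1/4$ on one of them. From now on take $R=r_0/2$. Then $\p_\lambda H\geq c$, and together with \eqref{eq:Hbounds},
\[
\p_\lambda H\geq cb .
\]

\emph{Step 2: the Lipschitz bound.} For $j\in\{1,2,3\}$, let $\eta\in C_c^\infty(B_{j+1/2})$ with $\eta=1$ in $B_j$. With $T,v,E$ as in \eqref{eq:deform}, set $w:=(v-u)/|h|$ and $u_\tau:=u+\tau(v-u)$. Subtracting the equations at $Tx$ and at $x$,
\begin{equation}\label{eq:w}
\int(w(x)-w(y))K(x,y)\dd y+B(x)w(x)=G(x),
\end{equation}
where
\begin{gather*}
K(x,y):=k_R(x-y)\int_0^1J'(u_\tau(x)-u_\tau(y))\dd\tau\geq0,\qquad B(x):=\int_0^1\p_\lambda H(x,u_\tau(x))\dd\tau\geq cb,\\
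G(x):=|h|^{-1}\bigl[E(x)+H(x,v(x))-H(Tx,v(x))\bigr].
\end{gather*}
We have $|G|\leq Cb$, and $w$ has compact support. Evaluating \eqref{eq:w} at the extrema of $w$ gives $|w|\leq C$. With $j=3$, this is a Lipschitz bound for $u$ in $B_3$.

\emph{Step 3: a small H\"older exponent.} Let $j\leq2$. The functions $u_\tau$ are uniformly Lipschitz in $B_3$. For $x,x'\in B_{j+5/8}$ and $\rho:=|x-x'|$, it follows that
\[
K(x,y)\leq C|x-y|^{-d},\qquad |K(x,y)-K(x',y)|\leq C\rho^\theta|x-y|^{-d-\theta}\quad\text{if }|x-y|\geq2\rho .
\]
By \eqref{eq:m}, the integrand in \eqref{eq:deform} is bounded by $C|h||x-y|^{1-d}$, and its gradient in $x$ by $C|h||x-y|^{-d}$. So $E/|h|$ is uniformly log-Lipschitz. Hence $[B]_{C^{0,\alpha}}+[G]_{C^{0,\alpha}}\leq C_\alpha b$ in $B_{j+5/8}$ for $\alpha<\theta$.

Let $S:=[w]_{C^{0,\alpha}(\R^d)}$. Since $w$ is Lipschitz with compact support, $w(x)-w(x')=S\rho^\alpha$ for some $x\neq x'$. As $|w|\leq C$, in bounding $S$ we may assume that $\rho$ is small. Then $x,x'\in B_{j+5/8}$, and \eqref{eq:w} gives
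\begin{equation}\label{eq:S}
\int\Delta\dd y+c_1bS\rho^\alpha\leq C_\alpha b\rho^\alpha,\qquad
\Delta:=(w(x)-w(y))K(x,y)-(w(x')-w(y))K(x',y).
\end{equation}
Since $b\geq1$, we get $S\leq C_\alpha$ as soon as $\int\Delta\geq-\frac12c_1S\rho^\alpha$.

Let $N\geq2$. We have $\Delta\geq(w(x')-w(y))(K(x,y)-K(x',y))$, and so
\begin{equation}\label{eq:outer}
\int_{|y-x|>N\rho}\Delta\dd y\geq-\frac{CN^{\alpha-\theta}}{\theta-\alpha}\,S\rho^\alpha .
\end{equation}
By concavity, $w(y)-w(x)\leq S(|y-x'|^\alpha-\rho^\alpha)\leq\alpha S\rho^{\alpha-1}|y-x|$. Likewise $w(x')-w(y)\leq\alpha S\rho^{\alpha-1}|y-x'|$. The integral of $\Delta$ over $B_{N\rho}(x)$ is therefore at least $-C\alpha NS\rho^\alpha$. Take $j=2$, choose $N$ large, and then choose $\alpha=\alpha_0\leq\theta/2$ small. We obtain $S\leq C$. Letting $h\to0$ gives $\|u\|_{C^{1,\alpha_0}(B_2)}\leq C$.

\emph{Step 4: every exponent below $\theta$.} Take $j=1$ and any $\alpha<\theta$. By Step 3,
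\[
|K(x,x+z)-K(x',x'+z)|\leq C\rho^{\alpha_0\theta}|z|^{-d}.
\]
In the integral of $\Delta$ over $B_{N\rho}(x)$, we replace the domain of the second term by $B_{N\rho}(x')$. This costs at most $CN^{\alpha-1}S\rho^\alpha$. By the choice of $x$ and $x'$, we have $w(x)-w(x+z)\geq w(x')-w(x'+z)$. Hence
\[
\int_{B_{N\rho}(x)}\Delta\dd y\geq-CN^{\alpha-1}S\rho^\alpha-C\rho^{\alpha_0\theta}S\int_{B_{N\rho}}|z|^{\alpha-d}\dd z
\geq-C_\alpha\bigl(N^{\alpha-1}+N^\alpha\rho^{\alpha_0\theta}\bigr)S\rho^\alpha .
\]
Choose $N$ large and then restrict to small $\rho$. By \eqref{eq:S} and \eqref{eq:outer}, $S\leq C_\alpha$. Letting $h\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:elliptic} when $\sigma\leq0$]
Assume $\|u\|_{L^\infty(B_2)}+\Tail(u)\leq1$ and fix $x_0\in B_{3/2}$. It suffices to find an affine function $\ell$ such that
\begin{equation}\label{eq:pointwise}
|u-\ell|\leq C|x-x_0|^{1+\alpha}\qquad\text{in }B_{1/2}(x_0).
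\end{equation}
Let $\omega(r):=\sup_{B_r(x_0)}|u-u(x_0)|$. We have $\omega(r)\leq1800r^2$ for $1/30\leq r\leq1/2$. If this inequality holds for all $r\leq1/2$, take $\ell=u(x_0)$.

Otherwise let $r\leq1/30$ be the largest radius at which equality holds, and set
\[
\tilde u(x):=\frac{u(x_0+rx)-u(x_0)}{1800r^2}.
\]
Then $\sup_{B_1}|\tilde u|=1$ and $|\tilde u(x)|\leq|x|^2$ for $1\leq|x|\leq1/(2r)$. The region $|y|>1/(2r)$ contributes at most $Cr^{sp+m-2(p-1)}\leq C$ to the integral in Proposition~\ref{p:elliptic}. So that proposition applies to $\tilde u$ with a universal $\Lambda$. Together with the quadratic growth, it gives $|\tilde u(x)-\nabla\tilde u(0)\cdot x|\leq C|x|^{1+\alpha}$ for $|x|\leq1$, and the bound $C|x|^2$ for $1\leq|x|\leq1/(2r)$. Scaling back yields \eqref{eq:pointwise}.
\end{proof}

\end{document}
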